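\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\bY}{\mathbb{Y}}
\allowdisplaybreaks

\begin{document}

\title{The Tradeoff Region of Secure Exact-Repair Regenerating Codes for All Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An $(n,k,d,\ell)$ secure exact-repair regenerating code must hide the stored file from an eavesdropper who sees all data sent to repair any $\ell$ nodes. Shao, Liu, Tian and Shen showed that the storage-bandwidth tradeoff region of such codes has a single corner point when $\ell$ is large, and that it has two when $(n,k,d,\ell)=(7,6,6,1)$. This paper determines the region for all $1\le\ell<k\le d<n$, with no linearity assumption. It consists of the pairs that dominate a convex combination of $k-\ell$ explicit points, and these points are attained by moulin codes with coset precoding. The converse rests on a family of entropy inequalities for exact repair. They are obtained by repeatedly observing the nodes through channels built from conditional copies of the code, along a random schedule whose weights can be computed exactly.
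\end{abstract}

\section{Introduction}
A distributed storage system has to survive the loss of nodes, and it has to rebuild a lost node at low cost. Regenerating codes were introduced by Dimakis et al.\ \cite{Dimakis} to study the two requirements together. In an $(n,k,d)$ \emph{exact-repair regenerating code}, a file of size $B$ is spread over $n$ nodes of capacity $\alpha$. Any $k$ nodes determine the file, and the content of any node can be rebuilt from messages of size $\beta$ sent by any $d$ other nodes.

The best known tradeoff between $\alpha/B$ and $\beta/B$ is that of the cascade codes of Elyasi and Mohajer \cite{Cascade}, and of the moulin codes of Duursma, Li and Wang \cite{Moulin}, which have the same parameters. This tradeoff was recently shown to be optimal when $k=d$ \cite{Tian26} and when $k=4$ \cite{K4}. The case of linear codes is treated in \cite{Linear}.

The $(n,k,d,\ell)$ \emph{secure} problem \cite{PRR,SRK} adds an eavesdropper who sees everything that can be sent to repair $\ell$ nodes and who must learn nothing about the file. Shah, Rashmi and Kumar \cite{SRK} gave one achievable point, known as the SRK point. It was shown to be the only corner point of the tradeoff region for several small or extreme parameter choices in \cite{TACB,YSY}. Shao, Liu, Tian and Shen \cite{SLTS} extended this to all $\ell$ above a threshold $\ell^*(k,d)$, and they determined the $(7,6,6,1)$ region, which has two corner points. Ye, Liu, Shum and Yeung \cite{YLSY} found the exact threshold for $k=d=n-1$ and gave further sufficient conditions for $k<d$. Elmahdy, Kleckler and Mohajer \cite{EKM} constructed secure codes with several corner points for $k=d$ and every $n$. To our knowledge, no secure region with $k<d$ and more than one corner point has been determined.

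This paper has two main results.
\begin{itemize}
\item We determine the tradeoff region for \emph{every} $(n,k,d,\ell)$. In particular, the storage bound of \cite{SLTS}, which requires $\ell\ge\ell^*(k,d)$, is replaced by the exact minimum storage for all $\ell\geq1$.
\item We prove a family of entropy inequalities that holds for arbitrary random variables satisfying the exact-repair conditions. These inequalities are the core of the converse. They also imply that cascade codes are optimal when there is no eavesdropper.
\end{itemize}

The converse starts from Tian's proof for $k=d$ \cite{Tian26}, which combines Duursma's ordered repair bound \cite{Duursma} with conditional copies in the sense of Zhang and Yeung \cite{ZY}. Lemma~\ref{lem:round} below is an adaptation of that step. The new ingredients are a random schedule that reuses the copies at all $d+1$ nodes, the analysis of this schedule, and a comparison argument that brings in secrecy. The code used for achievability is the moulin code of \cite{Moulin}, and the precoding is the coset coding of Ozarow and Wyner \cite{OW}. What we add on that side is a bound on the leakage.

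\section{Problem Formulation and Known Results}
We use the model of \cite{SLTS}. Let $1\le\ell<k\le d<n$. A uniform message $\sM$ and an independent uniform key are encoded into node contents $\sW_1,\dots,\sW_n$. For every node $j$, every group $\mathcal B\not\ni j$ of $d$ helpers and every $i\in\mathcal B$, the repair message $\sS^{\mathcal B}_{i\to j}$ is a function of $\sW_i$. All alphabets are finite. The logarithms of the alphabet sizes of $\sM$, $\sW_i$ and $\sS^{\mathcal B}_{i\to j}$ are denoted by $B$, $\alpha$ and $\beta$. We write $\sW_{\mathcal A}=(\sW_i:i\in\mathcal A)$, and $\sS_{\to j}$ for the collection of all messages to node $j$ over all groups. The code must satisfy:
\begin{itemize}
\item (message recovery) $\sM$ is a function of $\sW_{\mathcal A}$ whenever $|\mathcal A|=k$;
\item (node regeneration) $\sW_j$ is a function of $(\sS^{\mathcal B}_{i\to j}:i\in\mathcal B)$ for every group $\mathcal B$;
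\item (repair secrecy) $I(\sM;(\sS_{\to j}:j\in\cE))=0$ whenever $|\cE|=\ell$.
\end{itemize}
The region $\mathcal R_{n,k,d,\ell}$ is the closure of the set of pairs $(\bar\alpha,\bar\beta)=(\alpha/B,\beta/B)$ of such codes.

Let $T=\sum_{i=\ell+1}^k(d+1-i)$. The SRK point is $(d/T,1/T)$. Theorem~1 of \cite{SLTS} states that $\bar\beta\ge1/T$ always holds, and that $\bar\alpha\ge d/T$ holds if $T\le d+\sqrt{d\ell}$. For $k=d=n-1$, the SRK point is the only corner point if and only if $\ell\ge(d-1)/4$ \cite{YLSY}. None of these results is needed in our proofs.

\section{New Results}
Throughout the paper $s:=d-k$ and $0^0:=1$. For integers $z,\mu\ge0$, put
\begin{align}
A_\mu(z):=\sum_{t=0}^{\mu}s^{\mu-t}\binom zt,\qquad F_\mu(z):=zA_\mu(z)-\binom z{\mu+1},
\end{align}
and let $A_{-1}(z):=0$. Thus $A_\mu(z)$ is the coefficient of $x^\mu$ in $(1+x)^z/(1-sx)$. This gives the first two of the following identities, and the last two follow from them (here $z\ge1$):
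\begin{align}
A_\mu(z)&=A_\mu(z-1)+A_{\mu-1}(z-1),\label{eq:I1}\\
A_\mu(z)&=sA_{\mu-1}(z)+\tbinom z\mu,\label{eq:I2}\\
A_\mu(z)&=(s+1)A_{\mu-1}(z-1)+\tbinom{z-1}\mu,\label{eq:I3}\\
F_\mu(z)&=F_\mu(z-1)+(z+s)A_{\mu-1}(z-1).\label{eq:I4}
\end{align}
For $\mu\in[1:k-\ell]$, define
\begin{align}
B_\mu:=F_\mu(k-\ell),\qquad (\bar\alpha_\mu,\bar\beta_\mu):=\left(\frac{A_\mu(k)}{B_\mu},\frac{A_{\mu-1}(k-1)}{B_\mu}\right).
\end{align}
By \eqref{eq:I4} we have $B_1=T$, so $\mu=1$ gives the SRK point.

\begin{thm}\label{thm:main}
For all $1\le\ell<k\le d<n$,
\begin{align}
\mathcal R_{n,k,d,\ell}=\operatorname{conv}\bigl\{(\bar\alpha_\mu,\bar\beta_\mu):\mu\in[1:k-\ell]\bigr\}+\mathbb R_{\ge0}^2 .
\end{align}
Moreover, every pair in the region dominates a point of the polygonal path that joins these $k-\ell$ points in order.
\end{thm}

Achievability is proved in Section~\ref{sec:code} and the converse in Section~\ref{sec:conv}. For $k=d=n-1$ the points are those of the layered codes in \cite[Theorem~2]{SLTS}, so those codes are optimal for all $n$ and $\ell$. For $k<d$, the $(n,3,6,1)$ region has the two corner points $(\frac23,\frac19)$ and $(\frac{21}{32},\frac5{32})$. The $(n,4,13,1)$ region has the three corner points $(\frac{13}{33},\frac1{33})$, $(\frac{123}{332},\frac{12}{332})$ and $(\frac{1111}{3000},\frac{111}{3000})$.

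\begin{cor}\label{cor}
The minimum of $\bar\alpha$ over $\mathcal R_{n,k,d,\ell}$ is $\min_{\mu\in[1:k-\ell]}A_\mu(k)/F_\mu(k-\ell)$. The SRK point is the only corner point if and only if $T\,A_2(k)\ge d\,F_2(k-\ell)$.
\end{cor}

We now state the inequalities behind the converse. A \emph{repair system with $d$ helpers} is a collection of finite random variables $\sW_i$ and $\sS_{i\to j}$, for distinct $i,j\in[1:d+1]$, such that $\sS_{i\to j}$ is a function of $\sW_i$ and $\sW_j$ is a function of $\sS_{\to j}=(\sS_{i\to j}:i\ne j)$. The joint distribution is otherwise arbitrary, and no recovery or secrecy condition is imposed. Given $k\le d$, let $a$, $f$ and $b$ be the averages of
\begin{align}
H(\sW_1),\qquad H(\sW_{[1:k]}),\qquad \tfrac1d\,I(\sW_{[1:k]};\sS_{\to1})\label{eq:afb}
\end{align}
over all relabelings of the nodes. Define
\begin{align}
\psi(t)&:=\sum_{m=0}^t(s+1)^m\binom tm\Big/\binom km, &\kappa_t&:=\frac{\psi(t)-1}{s+1}, && t\in[0:k],\\
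\varphi(t)&:=k(\kappa_{t+1}-\kappa_t), && && t\in[0:k-1],\\
\gamma_h&:=\frac1{\varphi(h-1)}-\frac1{\varphi(h)}, && && h\in[1:k-1].
\end{align}
The beta integral $1/\binom km=(k+1)\int_0^1x^m(1-x)^{k-m}dx$ gives $\psi(t)=(k+1)\int_0^1(1+sx)^t(1-x)^{k-t}dx$, and hence
\begin{align}
\varphi(t)=k(k+1)\int_0^1x(1+sx)^t(1-x)^{k-1-t}\,dx.\label{eq:int}
\end{align}
So $\varphi(0)=1$, $\varphi$ is strictly increasing, and $\gamma_h>0$. By the Cauchy--Schwarz inequality, $\varphi$ is log-convex.

\begin{thm}\label{thm:ineq}
Let $2\le k\le d$ and $r\in[1:k-1]$. Every repair system with $d$ helpers satisfies
\begin{align}
(s+1)\,b\ \ge\ \sum_{h=1}^r\gamma_h\bigl[a-\kappa_h(ka-f)\bigr].\label{eq:main}
\end{align}
The two sides are equal at $(a,b,f)=(A_\mu(k),A_{\mu-1}(k-1),F_\mu(k))$ for $\mu=r-1$ and for $\mu=r$.
\end{thm}

Since $\kappa_1=1/k$ and $\kappa_h$ is strictly increasing, \eqref{eq:main} has the form
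\begin{align}
b\ge\lambda_{k,r}f-\eta_{k,r}a,\qquad \lambda_{k,r}>0,\quad \eta_{k,1}=0,\quad \eta_{k,r}>0\ \ (r\ge2),\label{eq:lin}
\end{align}
where the dependence on $s$ is suppressed. The equality at $\mu=1$ shows that $\lambda_{k,1}=1/F_1(k)$.

The triples in Theorem~\ref{thm:ineq} are the parameters of the cascade codes. Any $d+1$ nodes of a code without secrecy satisfy $a\le\alpha$, $b\le\beta$ and $f\ge B$. Hence \eqref{eq:lin}, together with the cut-set bounds $B\le(k-1)\alpha+(s+1)\beta$ and $B\le k\alpha$ of \cite{Dimakis}, supplies every edge of the cascade tradeoff. That tradeoff is therefore optimal for all $(n,k,d)$.

\section{An $(n,k,d,\ell)$ Code Construction}\label{sec:code}
We describe the moulin code \cite{Moulin} in a form that makes the leakage easy to bound, and we prove the properties that we use. Fix $\mu\in[1:k-\ell]$ and a finite field $\mathbb F$ with more than $\binom n\ell B_\mu$ elements. Write $\bU=\mathbb F^d=\bX\oplus\bV$, where $\bX$ is spanned by the first $k$ coordinate vectors and $\bV$ by the last $s$. Give node $i$ the vector $u_i=(1,z_i,\dots,z_i^{d-1})$, where $z_1,\dots,z_n\in\mathbb F$ are distinct.

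Let $\bG=T(\bV)\otimes\Lambda(\bX)$ be the tensor algebra of $\bV$ times the exterior algebra of $\bX$, graded by total degree. Its part $\bG_t$ of degree $t$ has dimension $A_t(k)$. For $v\in\bV$, $x\in\bX$, $\xi\in\bU^*$ and $g=v_1\cdots v_p\otimes\omega$, define
\begin{align*}
\partial_{v+x}\,g&=\sum_{t=0}^p(-1)^tv_1\cdots v_t\,v\,v_{t+1}\cdots v_p\otimes\omega+(-1)^pv_1\cdots v_p\otimes(x\wedge\omega),\\
\iota_\xi\, g&=\xi(v_1)\,v_2\cdots v_p\otimes\omega+(-1)^pv_1\cdots v_p\otimes(\xi\lrcorner\,\omega).
\end{align*}
Here $\lrcorner$ denotes contraction, and the first term of $\iota_\xi g$ is absent when $p=0$. For all $u\in\bU$,
\begin{align}
\partial_u^2=0,\qquad \iota_\xi\partial_u+\partial_u\iota_\xi=\xi(u)\,\mathrm{id}.\label{eq:car}
\end{align}
On $T(\bV)$ these identities follow from the recursion $\partial_v(v_1\tau)=vv_1\tau-v_1\partial_v\tau$. On $\Lambda(\bX)$ they are standard. The cross terms cancel because of the sign $(-1)^p$. Since $\partial_u$ is linear in $u$, the operators $\partial_u$ anticommute.

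Let $e_1,\dots,e_d$ be a basis of $\bU$ with dual basis $e_1^*,\dots,e_d^*$, and put $\Delta g=\sum_t\iota_{e_t^*}g\otimes e_t$. Then \eqref{eq:car} gives
\begin{align}
\Delta\partial_ug+(\partial_u\otimes\mathrm{id})\Delta g=g\otimes u.\label{eq:hom}
\end{align}

We need one dimension count. For a set $\cE$ of $c\le k$ nodes, let $\bY^{\cE}=\sum_{j\in\cE}\partial_{u_j}\bG$. Then
\begin{align}
\dim(\bG/\bY^{\cE})_t=A_t(k-c).\label{eq:dim}
\end{align}
To see this, let $c<k$ and $j\notin\cE$, and choose $\xi$ with $\xi(u_j)=1$ and $\xi(u_i)=0$ for $i\in\cE$. Both $\partial_{u_j}$ and $\iota_\xi$ act on $\bG/\bY^\cE$, and by \eqref{eq:car} the kernel of $\partial_{u_j}$ on this space equals its image. So adding $j$ to $\cE$ divides the generating function of the dimensions by $1+x$.

A codeword is a linear functional $\phi$ on $\bG_\mu\otimes\bU$ that vanishes on $\Delta\bG_{\mu+1}$. Let $\mathcal C$ be the space of codewords. Node $i$ stores the restriction of $\phi$ to $\bG_\mu\otimes u_i$. To repair node $j$, it sends the restriction to $\partial_{u_j}\bG_{\mu-1}\otimes u_i$, whatever the repair group is. By \eqref{eq:dim} and \eqref{eq:I1}, these consist of $A_\mu(k)$ and $A_{\mu-1}(k-1)$ symbols, respectively. Three properties remain to be checked.
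\begin{itemize}
\item[1)] \emph{Repair from any $d$ nodes.} The vectors of the helpers span $\bU$, so the messages determine $\phi$ on $\partial_{u_j}\bG_{\mu-1}\otimes\bU$. By \eqref{eq:hom}, $\phi(g\otimes u_j)=\phi((\partial_{u_j}\otimes\mathrm{id})\Delta g)$ for every $g\in\bG_\mu$, and the right side is known.

\item[2)] \emph{Recovery from any $k$ nodes.} Suppose that $k$ nodes store zero. Their vectors span a complement of $\bV$ in $\bU$. Let $\bG_\mu^p$ be the part of $\bG_\mu$ of degree $p$ in $T(\bV)$. For $g=\tau\otimes\omega\in\bG^p_\mu$ and $v\in\bV$, we have $\Delta(v\tau\otimes\omega)\in g\otimes v+\bG_\mu^{p+1}\otimes\bX$. So if $\phi$ vanishes on $\bG_\mu^{p+1}\otimes\bU$, then it vanishes on $\bG^p_\mu\otimes\bV$, and hence on $\bG_\mu^p\otimes\bU$. Downward induction from $\bG_\mu^{\mu+1}=0$ gives $\phi=0$.

\item[3)] \emph{Secrecy.} Let $|\cE|=\ell$, and let $\mathcal C_\cE$ be the space of codewords for which all messages to $\cE$ are zero. It contains every functional that vanishes on $\Delta\bG_{\mu+1}+\bY^\cE_\mu\otimes\bU$. By \eqref{eq:hom}, $\Delta\bY^\cE_{\mu+1}$ lies in $\bY^\cE_\mu\otimes\bU+\bG_\mu\otimes\operatorname{span}(u_j:j\in\cE)$, a subspace of codimension $(d-\ell)A_\mu(k-\ell)$. A complement of $\bY^\cE_{\mu+1}$ in $\bG_{\mu+1}$ has dimension $A_{\mu+1}(k-\ell)$. Using \eqref{eq:I2}, we get
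\begin{align*}
\dim\mathcal C_\cE\ge(d-\ell)A_\mu(k-\ell)-A_{\mu+1}(k-\ell)=B_\mu .
\end{align*}
There is a linear map $\pi:\mathcal C\to\mathbb F^{B_\mu}$ that is surjective on every $\mathcal C_\cE$. Indeed, it suffices to avoid the zeros of a product of $\binom n\ell$ determinants, which is a nonzero polynomial of degree $\binom n\ell B_\mu<|\mathbb F|$. Use the key to choose $\phi$ uniformly in $\pi^{-1}(\sM)$. Given what the eavesdropper sees, $\phi$ is uniform on a coset of $\mathcal C_\cE$, so $\sM=\pi(\phi)$ is still uniform.
\end{itemize}
Thus $(\bar\alpha_\mu,\bar\beta_\mu)$ is achievable. Running independent codes side by side and enlarging alphabets gives the rest of the region in Theorem~\ref{thm:main}.

\section{Proof of the Converse Results}\label{sec:conv}
\subsection{Proof of Theorem~\ref{thm:ineq}}
In this subsection and in the Appendix, $n=d+1=k+s+1$. The proof uses the following ingredients.
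\begin{itemize}
\item[1)] \emph{Symmetry.} Take $n!$ independent copies of the system, one for each relabeling of the nodes, and combine them node by node. This multiplies $a$, $f$ and $b$ by $n!$. We may therefore assume that every permutation of the nodes preserves the joint distribution, up to renaming the letters of the alphabets.

A channel with input $\sW_j$ can then be \emph{moved} to any node $v$ by the transposition of $j$ and $v$. If $\sU_j$ and $\sU_v$ are the two outputs, then $H(\sW_v|\sU_v)=H(\sW_j|\sU_j)$, and $H(\sS_{v\to i}|\sU_v)=H(\sS_{j\to i}|\sU_j)$ for all $i\notin\{j,v\}$.

\item[2)] \emph{Rounds.} A round consists of an order on $[1:k]$ and a tuple $\sU=(\sU_1,\dots,\sU_n)$ obtained by passing $\sW_1,\dots,\sW_n$ through independent channels. For $j\in[1:k]$, let $O_j$ be the set of predecessors of $j$ in the order. For $v>k$, put $O_v=[1:k]$. The \emph{output} of the round at $j\in[1:k]$ is $(\sU,\sW_{O_j})$. Its conditional law given $\sW_j$ is a new channel, which can be used in later rounds.

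\item[3)] \emph{Words.} A \emph{letter} is a pair $(j,P)$ with $j\in[1:k]$ and $P\subseteq[1:k]\setminus\{j\}$. Its weight is
\begin{align*}
\nu(P):=\int_0^1u^{n-1}(u^s)^{|P|}(1-u^s)^{k-1-|P|}\,du\ \ge0 .
\end{align*}
For every $Q\subseteq[1:k]\setminus\{j\}$, the binomial theorem gives
\begin{align}
\sum_{P:\ Q\subseteq P\subseteq[1:k]\setminus\{j\}}\nu(P)=\frac1{n+s|Q|}.\label{eq:mom}
\end{align}
A \emph{word} of length $g\ge1$ is a sequence $\sigma=(j_1,P_1,\dots,j_{g-1},P_{g-1},j_g)$ of $g-1$ letters followed by a node $j_g\in[1:k]$. Its weight is $w(\sigma)=\prod_{t<g}\nu(P_t)$, and the weight of a set of words is the sum of their weights. The \emph{children} of $\sigma$ are the words $(\sigma,P,j)$, and its \emph{suffixes} are the words $(j_t,P_t,\dots,j_g)$. The words of length $g$ have total weight $k(k/n)^{g-1}$, so all sums over words below converge absolutely.

\item[4)] \emph{Channels indexed by words.} For each word $\sigma$ ending in $j$ and each $Q\subseteq[1:k]\setminus\{j\}$, we define a channel $C(\sigma;Q)$ with input $\sW_j$. If $\sigma=(j)$, it is the conditional law of $\sW_Q$ given $\sW_j$. If $\sigma=(\sigma',P,j)$, draw an order uniformly among those with $O_j=Q$, and run the round in which each node $v\in[1:n]$ uses the channel $C(\sigma';P\cap O_v)$, moved to $v$. Then $C(\sigma;Q)$ is the conditional law, given $\sW_j$, of the order together with $(\sU,\sW_Q)$.

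Let $\mathsf V$ denote the output of $C(\sigma;Q)$, and put
\begin{align*}
x(\sigma;Q)&:=H(\sW_j|\mathsf V),& y_i(\sigma;Q)&:=\mathbf 1\{i\in Q\}\,H(\sS_{j\to i}|\mathsf V),\\
x(\sigma)&:=\mathbb E\,x(\sigma;O_j),& y_i(\sigma)&:=\mathbb E\,y_i(\sigma;O_j),
\end{align*}
where the expectation is over a uniformly random order and $y_j:=0$.

\item[5)] \emph{Heights.} For a word of length $g$, define sets backwards by $J_g=\{j_g\}$, $G_g=\emptyset$ and
\begin{align}
J_t=\{j_t\}\cup(J_{t+1}\cap P_t),\qquad G_t=\{j_t\}\cup(G_{t+1}\cap P_t).\label{eq:back}
\end{align}
The \emph{height} of the word is $\max_t|J_t|$. The height of its parent is then $\max_t|G_t|$, which we take as the definition when $g=1$. Say that $j_g$ \emph{survives to $t$} if it lies in $P_{t'}$ for all $t\le t'<g$. In that case $J_t$ is the disjoint union of $G_t$ and $\{j_g\}$, and otherwise $J_t=G_t$. So the height of a word equals that of its parent or exceeds it by one.

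Let $\cL_h$ be the set of words of height less than $h$, and let $\cS_h$ be the set of words of height $h$ whose parent has height $h-1$. Let $\cD$ be the set of words whose last node survives to $1$. It is the disjoint union of the sets $\cD_h:=\cD\cap\cS_h$.
\end{itemize}

The following four lemmas are proved in the Appendix.

\begin{lemma}\label{lem:round}
In every round, and for every $i\in[1:k]$,
\begin{align}
\sum_{j=1}^kH(\sW_j|\sU,\sW_{O_j})&\ge f-na+\sum_{v=1}^nH(\sW_v|\sU_v),\label{eq:P}\\
H(\sW_i|\sU,\sW_{O_i})+\sum_{j\le k:\ i\in O_j}H(\sS_{j\to i}|\sU,\sW_{O_j})&\le\sum_{v\le n:\ i\in O_v}H(\sS_{v\to i}|\sU_v).\label{eq:Q}
\end{align}
If $\sU$ is constant, the left side of \eqref{eq:Q} is at most $(d-|O_i|)\,b$.
\end{lemma}

\begin{lemma}\label{lem:rec}
The words of length one satisfy, for every $i\in[1:k]$,
\begin{align}
\sum_{j}x(j)=f,\qquad x(i)+\sum_{j\ne i}y_i(j)\le\frac{n+s}2\,b.\label{eq:root}
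\end{align}
For every word $\sigma$ and every $i\in[1:k]$ other than its last node,
\begin{align}
\sum_{P}\nu(P)\sum_jx(\sigma,P,j)&\ge x(\sigma)-a+\frac fn,\label{eq:RP}\\
\sum_{P\ni i}\nu(P)\Bigl[x(\sigma,P,i)+\sum_{j\ne i}y_i(\sigma,P,j)\Bigr]&\le y_i(\sigma).\label{eq:RQ}
\end{align}
Moreover, $x(\sigma)\le x(\sigma')$ whenever $\sigma'$ is a suffix of $\sigma$.
\end{lemma}

\begin{lemma}\label{lem:count}
For $h\in[1:k-1]$,
\begin{align*}
w(\cS_h)=\frac n{\psi(h)},\qquad w(\cL_h)=\frac n{s+1}\bigl(k-w(\cS_h)\bigr),\qquad w(\cD_h)=\frac{k(n+s)}{2(s+1)}\,\gamma_h .
\end{align*}
\end{lemma}

\begin{lemma}\label{lem:comp}
Let $h\in[1:k-1]$. Let $z$ be a bounded nonnegative function on words such that $z(\sigma)\ge z(\sigma')$ whenever $\sigma'$ is a suffix of $\sigma$. Then
\begin{align*}
\frac1{w(\cD_h)}\sum_{\sigma\in\cD_h}w(\sigma)z(\sigma)\le\frac1{w(\cS_h)}\sum_{\sigma\in\cS_h}w(\sigma)z(\sigma).
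\end{align*}
\end{lemma}

We prove \eqref{eq:main} by bounding $\sum_{\sigma\in\cD}w(\sigma)x(\sigma)$ from both sides.

For the upper bound, fix $i$ and start from the inequality in \eqref{eq:root}. Replace each term $y_i(\sigma)$ by the left side of \eqref{eq:RQ}, repeat this any finite number of times, and then discard the remaining $y_i$ terms, which are nonnegative. The $x$ terms produced in this way are those of the words that end in $i$ and have $i$ in all their sets $P_t$. Each appears once, with its weight. Passing to the limit and summing over $i$ gives
\begin{align}
\sum_{\sigma\in\cD}w(\sigma)x(\sigma)\le\frac{k(n+s)}2\,b.\label{eq:up}
\end{align}

For the lower bound, fix $h\in[1:k-1]$. The disjoint union $\cL_h\cup\cS_h$ consists exactly of the words of length one and the children of the words in $\cL_h$. Multiply \eqref{eq:RP} by $w(\sigma)$, sum over $\sigma\in\cL_h$, add the identity in \eqref{eq:root}, and cancel the sum over $\cL_h$ from both sides. This gives
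\begin{align}
\sum_{\sigma\in\cS_h}w(\sigma)x(\sigma)\ge f-w(\cL_h)\Bigl(a-\frac fn\Bigr).\label{eq:stop}
\end{align}
Hence
\begin{align*}
\sum_{\sigma\in\cS_h}w(\sigma)\bigl(a-x(\sigma)\bigr)
&\stackrel{(a)}{\le}a\,w(\cS_h)-f+w(\cL_h)\Bigl(a-\frac fn\Bigr)\\
&\stackrel{(b)}{=}(ka-f)\Bigl(1+\frac{w(\cL_h)}n\Bigr)\\
&\stackrel{(c)}{=}(ka-f)\,\kappa_h\,w(\cS_h),
\end{align*}
where $(a)$ is \eqref{eq:stop}, $(b)$ uses the second formula of Lemma~\ref{lem:count}, and $(c)$ uses the first two. By the last statement of Lemma~\ref{lem:rec}, Lemma~\ref{lem:comp} applies to $z=a-x$. Therefore
\begin{align}
\sum_{\sigma\in\cD_h}w(\sigma)x(\sigma)\ge w(\cD_h)\bigl[a-\kappa_h(ka-f)\bigr].\label{eq:low}
\end{align}
Sum \eqref{eq:low} over $h\in[1:r]$ and insert the value of $w(\cD_h)$. Since $x\ge0$, comparison with \eqref{eq:up} proves \eqref{eq:main}.

It remains to check the equality cases. Put $\rho=ka-f$. Summation by parts, with $\kappa_h-\kappa_{h-1}=\varphi(h-1)/k$, shows that the right side of \eqref{eq:main} equals
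\begin{align}
a-\frac rk\,\rho-\frac{a-\kappa_r\rho}{\varphi(r)}.\label{eq:abel}
\end{align}
At the triple with index $\mu\le k-1$ we have $\rho=\binom k{\mu+1}$. Iterating \eqref{eq:I3} gives
\begin{align*}
a=\sum_{m=1}^{\mu+1}(s+1)^{m-1}\binom{k-m}{\mu+1-m}=\kappa_{\mu+1}\,\rho .
\end{align*}
So the last fraction in \eqref{eq:abel} is $0$ for $\mu=r-1$ and $\rho/k$ for $\mu=r$. In both cases \eqref{eq:abel} equals $a-\frac{\mu+1}k\rho=A_\mu(k)-\binom{k-1}\mu$, which is $(s+1)b$ by \eqref{eq:I3}. This proves Theorem~\ref{thm:ineq}.

\subsection{Proof of the Converse Part of Theorem~\ref{thm:main}}
Take a secure code with normalized pair $(\bar\alpha,\bar\beta)$. Keep only $d+1$ of its nodes and the repair groups among them. All three requirements still hold. For $j\in[0:\ell]$, put $k_j=k-j$, $d_j=d-j$ and $\sZ_j=(\sS_{\to1},\dots,\sS_{\to j})$. Let $a_j$, $f_j$ and, for $j<\ell$, $b_j$ be the averages over all relabelings of the nodes of
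\begin{align*}
\frac1B\,H(\sW_{d+1}|\sZ_j),\qquad \frac1B\,H(\sW_{[j+1:k]}|\sZ_j),\qquad \frac1{Bd_j}\,I(\sW_{[j+1:k]};\sS_{\to j+1}|\sZ_j).
\end{align*}
Note that $\sZ_j$ determines $\sW_{[1:j]}$, and hence all messages sent by the nodes in $[1:j]$. We record three facts.

First, $f_j=f_{j+1}+d_jb_j$, because $\sS_{\to j+1}$ determines $\sW_{j+1}$. Message recovery and repair secrecy give $H(\sW_{[\ell+1:k]}|\sZ_\ell)\ge H(\sM|\sZ_\ell)=B$. Therefore
\begin{align}
f_j\ge1+\sum_{i=j}^{\ell-1}d_ib_i,\qquad a_\ell\ge\frac1{k-\ell}.\label{eq:f}
\end{align}

Second, given $\sZ_j$, only $d_j$ of the messages in $\sS_{\to j+1}$ are unknown. So $b_j$ is at most the average of $H(\sS_{d+1\to j+1}|\sZ_j)/B$. This message is a function of $\sW_{d+1}$ and a part of $\sZ_{j+1}$, so $a_{j+1}\le a_j-b_j$. Therefore
\begin{align}
a_j\le\bar\alpha-\sum_{i<j}b_i,\qquad b_0\le\bar\beta.\label{eq:a}
\end{align}

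Third, conditionally on any value of $\sZ_j$, the nodes in $[j+1:d+1]$ form a repair system with $d_j$ helpers, and $d_j-k_j=s$. Apply \eqref{eq:lin} to it with $k_j$ in place of $k$. Average over the values of $\sZ_j$ and over relabelings, and use \eqref{eq:f} and \eqref{eq:a}. For all $j\in[0:\ell-1]$ and $r\in[1:k-\ell]$ we obtain
\begin{align}
b_j\ge\lambda_{k_j,r}\Bigl(1+\sum_{i=j}^{\ell-1}d_ib_i\Bigr)-\eta_{k_j,r}\Bigl(\bar\alpha-\sum_{i<j}b_i\Bigr).\label{eq:sys}
\end{align}
The right side is nondecreasing in every $b_i$. This allows a comparison with the codes of Section~\ref{sec:code}.

For $\mu\in[1:k-\ell]$, put $b_j^\mu=A_{\mu-1}(k_j-1)/B_\mu$. Then $b_0^\mu=\bar\beta_\mu$, and \eqref{eq:I1} and \eqref{eq:I4} give
\begin{align}
\bar\alpha_\mu-\sum_{i<j}b_i^\mu=\frac{A_\mu(k_j)}{B_\mu},\qquad 1+\sum_{i=j}^{\ell-1}d_ib_i^\mu=\frac{F_\mu(k_j)}{B_\mu},\qquad j\in[0:\ell].\label{eq:ref}
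\end{align}
Extend $\bar\alpha_\mu$, $\bar\beta_\mu$ and $b_j^\mu$ to real indices $\theta\in[1,k-\ell]$ by linear interpolation. By \eqref{eq:ref} and the equality cases of Theorem~\ref{thm:ineq}, the values $\bar\alpha_\theta$ and $(b_i^\theta)$ satisfy \eqref{eq:sys} with equality whenever $2\le r\le k-\ell$ and $\theta\in[r-1,r]$.

Choose $j$ for which $b_j$ is smallest. Then \eqref{eq:sys} with $r=1$ gives $F_1(k_j)b_j\ge1+b_j\sum_{i=j}^{\ell-1}d_i$. By \eqref{eq:I4} this says $Tb_j\ge1$. Hence $b_i\ge1/T=b_i^1$ for all $i$.

There is therefore a largest $\theta\in[1,k-\ell]$ such that $b_i\ge b_i^\theta$ for all $i\in[0:\ell-1]$. By \eqref{eq:a}, $\bar\beta\ge b_0\ge\bar\beta_\theta$. We show that also $\bar\alpha\ge\bar\alpha_\theta$.

Case 1: $\theta=k-\ell$. Here $B_\theta=(k-\ell)A_\theta(k-\ell)$. By \eqref{eq:a}, \eqref{eq:f} and \eqref{eq:ref},
\begin{align*}
\bar\alpha\ge a_\ell+\sum_{i<\ell}b_i\ge\frac1{k-\ell}+\sum_{i<\ell}b_i^\theta=\bar\alpha_\theta .
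\end{align*}

Case 2: $\theta<k-\ell$. By maximality of $\theta$, we have $b_j=b_j^\theta$ for some $j$. Take $r=\lfloor\theta\rfloor+1\in[2:k-\ell]$, and subtract from \eqref{eq:sys} the corresponding equality at $\theta$. Since $b_i\ge b_i^\theta$ for all $i$,
\begin{align*}
0=b_j-b_j^\theta\ge\eta_{k_j,r}(\bar\alpha_\theta-\bar\alpha).
\end{align*}
As $\eta_{k_j,r}>0$, it follows that $\bar\alpha\ge\bar\alpha_\theta$.

Thus $(\bar\alpha,\bar\beta)$ dominates the point $(\bar\alpha_\theta,\bar\beta_\theta)$ of the polygonal path. The path is compact, so this property passes to the closure. This completes the proof of Theorem~\ref{thm:main}.

\subsection{Proof of Corollary~\ref{cor}}
The first statement is immediate from Theorem~\ref{thm:main}. If $k-\ell=1$, there is one corner point, and the criterion holds because $A_2(k)=\binom k2+sd$ and $F_2(1)=sT$.

Let $k-\ell\ge2$. The criterion then reads $\bar\alpha_2\ge\bar\alpha_1$, which is clearly necessary. Assume that it holds. For $\mu\in[2:k-\ell]$, \eqref{eq:I4} and \eqref{eq:I1} give
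\begin{align*}
B_\mu=\sum_{z=1}^{k-\ell}(z+s)A_{\mu-1}(z-1)<T\,A_{\mu-1}(k-1),
\end{align*}
so $\bar\beta_\mu>\bar\beta_1$. If the region contained a pair with $\bar\alpha<\bar\alpha_1$, then by convexity it would contain such a pair with $\bar\beta<\min_{\mu\ge2}\bar\beta_\mu$. That pair dominates no point of the path with $\theta\le2$, and none with $\theta\ge2$. This contradicts Theorem~\ref{thm:main}.

\section{Concluding Remarks}
We have determined the tradeoff region of the $(n,k,d,\ell)$ secure exact-repair regenerating code problem for all parameters. The region does not depend on $n$, and it is attained by linear codes whose repair messages do not depend on the repair group.

Recovery and secrecy enter the converse only through $f_\ell\ge1$. If they are relaxed to $H(\sM|\sW_{\mathcal A})\le\epsilon B$ and a leakage of at most $\epsilon B$, this becomes $f_\ell\ge1-2\epsilon$. The region is therefore the same under weak secrecy and vanishing decoding error.

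Our construction is not economical in field size or in key length, and we have not tried to minimize either. We have also not treated an eavesdropper who reads the contents of further nodes without seeing their repair data.

\appendix[Proof of the Technical Lemmas]

\emph{Proof of Lemma~\ref{lem:round}.} By the chain rule, the left side of \eqref{eq:P} is $H(\sW_{[1:k]}|\sU)$, which is at least $f-I(\sW_{[1:n]};\sU)$. Since the channels are independent, $I(\sW_{[1:n]};\sU)\le\sum_vI(\sW_v;\sU_v)$. This proves \eqref{eq:P}.

Let $R=\{v\le n:i\in O_v\}$, which is the complement of $O_i\cup\{i\}$ in $[1:n]$, and let $\sS_R=(\sS_{v\to i}:v\in R)$. The pair $(\sW_{O_i},\sS_R)$ determines $\sW_i$. Hence
\begin{align}
H(\sS_R|\sU,\sW_{O_i})&=H(\sW_i|\sU,\sW_{O_i})+H(\sS_R|\sU,\sW_{O_i},\sW_i)\nonumber\\
&\ge H(\sW_i|\sU,\sW_{O_i})+\sum_{j\le k:\ i\in O_j}H(\sS_{j\to i}|\sU,\sW_{O_j})+H(\sS_{\to i}|\sU,\sW_{[1:k]}).\label{eq:chain}
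\end{align}
For the inequality, we expanded $\sS_R$ by the chain rule in the order of the round, with the nodes $v>k$ last, and replaced each message in a condition by the content of its sender. The left side of \eqref{eq:chain} is at most $\sum_{v\in R}H(\sS_{v\to i}|\sU_v)$, which gives \eqref{eq:Q}.

Now let $\sU$ be constant. By symmetry, the joint entropy of $t$ of the $d$ messages to $i$ depends only on $t$, and by submodularity it is concave in $t$. So
\begin{align*}
H(\sS_R|\sW_{O_i})\le H\bigl(\sS_R\,\big|\,(\sS_{v\to i}:v\in O_i)\bigr)\le\frac{|R|}dH(\sS_{\to i}).
\end{align*}
The last term of \eqref{eq:chain} is at least $\frac{|R|}dH(\sS_{\to i}|\sW_{[1:k]})$. The left side of \eqref{eq:Q} is therefore at most $\frac{|R|}dI(\sW_{[1:k]};\sS_{\to i})=(d-|O_i|)b$. \hfill$\blacksquare$

\emph{Proof of Lemma~\ref{lem:rec}.} The identity in \eqref{eq:root} is the chain rule. The inequality follows by averaging the last statement of Lemma~\ref{lem:round} over the order, since $\mathbb E(d-|O_i|)=d-\frac{k-1}2=\frac{n+s}2$.

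Let $\sigma$ end in $j_0$. The weights $\nu$ were chosen so that every function $\chi$ on the subsets of $[1:k]\setminus\{j_0\}$ satisfies
\begin{align}
\sum_{P\subseteq[1:k]\setminus\{j_0\}}\nu(P)\sum_{v=1}^n\mathbb E\,\chi(P\cap O_v)=\mathbb E\,\chi(O_{j_0}).\label{eq:bal}
\end{align}
It suffices to check this for the functions $\chi(P)=\mathbf 1\{Q\subseteq P\}$, which form a basis. Let $|Q|=t$. The probability that $Q\subseteq O_v$ is $1$ for the $s+1$ nodes $v>k$, is $1/(t+1)$ for the $k-t$ nodes of $[1:k]\setminus Q$, and is $0$ for $v\in Q$. By \eqref{eq:mom}, the left side of \eqref{eq:bal} is
\begin{align*}
\frac1{n+st}\Bigl(s+1+\frac{k-t}{t+1}\Bigr)=\frac1{t+1},
\end{align*}
which equals the right side.

Fix $P$, draw a uniformly random order, and run the round in which node $v$ uses $C(\sigma;P\cap O_v)$. By the definition of the channels, the averages of $H(\sW_j|\sU,\sW_{O_j})$ and of $\mathbf 1\{i\in O_j\}H(\sS_{j\to i}|\sU,\sW_{O_j})$ are $x(\sigma,P,j)$ and $y_i(\sigma,P,j)$. Also $H(\sW_v|\sU_v)=x(\sigma;P\cap O_v)$. If $i\in P\cap O_v$, then $i\notin\{j_0,v\}$, so $H(\sS_{v\to i}|\sU_v)=y_i(\sigma;P\cap O_v)$. Averaging \eqref{eq:P} and \eqref{eq:Q} therefore gives
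\begin{align*}
\sum_jx(\sigma,P,j)&\ge f-na+\sum_{v=1}^n\mathbb E\,x(\sigma;P\cap O_v),\\
\mathbf 1\{i\in P\}\Bigl[x(\sigma,P,i)+\sum_{j\ne i}y_i(\sigma,P,j)\Bigr]&\le\sum_{v=1}^n\mathbb E\,y_i(\sigma;P\cap O_v).
\end{align*}
Multiply by $\nu(P)$ and sum over $P$. Since $\sum_P\nu(P)=1/n$, identity \eqref{eq:bal} yields \eqref{eq:RP} and \eqref{eq:RQ}.

Finally, let $\sigma$ have length $g\ge2$, and let $\sigma^-$ be $\sigma$ without its first letter. We claim that $C(\sigma^-;Q)$ is a degraded version of $C(\sigma;Q)$ for every $Q$. For $g=2$ this holds because $\sW_Q$ is part of the output of $C(\sigma;Q)$. For $g\ge3$, write $\sigma=(\tau,P,j)$, so that $\sigma^-=(\tau^-,P,j)$. By induction, each channel $C(\tau^-;P\cap O_v)$ is a degraded version of $C(\tau;P\cap O_v)$. The order is part of the output, so we can degrade each $\sU_v$ accordingly, and the result is the output of $C(\sigma^-;Q)$. This proves the claim, and $x(\sigma)\le x(\sigma^-)$ follows by data processing. \hfill$\blacksquare$

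\emph{Proof of Lemma~\ref{lem:count}.} A letter $(j,P)$ acts on subsets of $[1:k]$ by $G\mapsto\{j\}\cup(G\cap P)$. By \eqref{eq:back}, this describes how $J_1$ and $G_1$ change when the letter is placed in front of a word.

For $|G|<h$, let $N(G)$ be the total weight of the finite sequences of letters that, applied successively to $G$, keep the size below $h$. The empty sequence is included, with weight $1$. For a fixed $i\notin G$, let $N^*(G)$ be the same total with the restriction that every letter has $i\in P$. Set both to zero when $|G|=h$. We claim that
\begin{align}
N(G)=\frac n{s+1}\Bigl(1-\frac{\psi(|G|)}{\psi(h)}\Bigr),\qquad
N^*(G)=\frac{n+s}{2(s+1)}\Bigl(1-\frac{\varphi(|G|)}{\varphi(h)}\Bigr).\label{eq:N}
\end{align}

Splitting off the first letter applied gives $N=1+KN$ and $N^*=1+K^*N^*$ on sets of size below $h$. Here
\begin{align*}
K\chi(G)=\sum_{(j,P)}\nu(P)\,\chi\bigl(\{j\}\cup(G\cap P)\bigr),
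\end{align*}
and $K^*$ is the same sum restricted to $P\ni i$. By \eqref{eq:mom}, $K1=k/n<1$ and $K^*1=(k-1)/(n+s)<1$, so each equation has a unique solution with the given boundary values. The prefactors in \eqref{eq:N} are $1/(1-K1)$ and $1/(1-K^*1)$. It therefore suffices to show that $\psi(|G|)$ is fixed by $K$ and $\varphi(|G|)$ is fixed by $K^*$ when $|G|\le k-2$.

Put $c_m=(s+1)^m/\binom km$. Then
\begin{align}
(k-m)(c_m+c_{m+1})=(n+sm)\,c_m,\qquad 0\le m\le k-1,\label{eq:c}
\end{align}
and
\begin{align*}
\psi(|G|)=\sum_{Q\subseteq G}c_{|Q|},\qquad \varphi(|G|)=\frac k{s+1}\sum_{Q\subseteq G}c_{|Q|+1}.
\end{align*}
The subsets of $\{j\}\cup(G\cap P)$ are the sets $Q$ and $Q\cup\{j\}$ with $Q\subseteq G\cap P$. Using \eqref{eq:mom}, we find that $K$ and $K^*$ map these two functions to
\begin{align*}
\sum_{Q\subseteq G}\frac{(k-|Q|)(c_{|Q|}+c_{|Q|+1})}{n+s|Q|}\qquad\text{and}\qquad
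\frac k{s+1}\sum_{Q\subseteq G}\frac{(k-1-|Q|)(c_{|Q|+1}+c_{|Q|+2})}{n+s(|Q|+1)},
\end{align*}
respectively. By \eqref{eq:c}, these are $\psi(|G|)$ and $\varphi(|G|)$. This proves \eqref{eq:N}.

Reading words from right to left, we have $w(\cL_h)=\sum_jN(\{j\})=\frac n{s+1}\bigl(k-\frac n{\psi(h)}\bigr)$, because $\psi(1)=n/k$. The set $\cL_h\cup\cS_h$ consists of the words of length one and the children of $\cL_h$, so $w(\cL_h)+w(\cS_h)=k+\frac knw(\cL_h)$. These two relations give the first two formulas of the lemma.

A word lies in $\cD_1\cup\dots\cup\cD_h$ if and only if its last node lies in every $P_t$ and $|G_t|<h$ for all $t$. This union therefore has weight $kN^*(\emptyset)=\frac{k(n+s)}{2(s+1)}\bigl(1-\frac1{\varphi(h)}\bigr)$. Taking differences in $h$ gives the third formula. \hfill$\blacksquare$

\emph{Proof of Lemma~\ref{lem:comp}.} Write $N(t)$ and $N^*(t)$ for the values of \eqref{eq:N} at $|G|=t$. For $t<h$, the ratio $N^*(t)/N(t)$ is a positive constant times
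\begin{align*}
\frac{\sum_{m=t}^{h-1}\bigl(\varphi(m+1)-\varphi(m)\bigr)}{\sum_{m=t}^{h-1}\varphi(m)} .
\end{align*}
Since $\varphi$ is log-convex, $\varphi(m+1)/\varphi(m)$ is nondecreasing in $m$. The ratio is therefore largest at $t=h-1$:
\begin{align}
N^*(t)\le\vartheta N(t)\quad\text{for all }t<h,\qquad \vartheta:=\frac{N^*(h-1)}{N(h-1)}.\label{eq:ratio}
\end{align}

A word lies in $\cS_h$ if and only if both of the following hold:
\begin{itemize}
\item[(i)] $|G_t|<h$ for all $t$;
\item[(ii)] for some $t$, $|G_t|=h-1$ and the last node survives to $t$.
\end{itemize}
Condition (i) is preserved when the first letter is deleted, and (ii) is preserved when a letter is placed in front. So the suffixes of a word in $\cS_h$ that lie in $\cS_h$ are exactly those of at least a certain length. Call a word of $\cS_h$ \emph{minimal} if no shorter suffix of it lies in $\cS_h$. A minimal word satisfies (ii) with $t=1$, so it lies in $\cD_h$ and has $|G_1|=h-1$.

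Fix $\sigma\in\cS_h$ and let $t(\sigma)=|G_1|$. The words of $\cS_h$ that have $\sigma$ as a suffix have total weight $w(\sigma)N(t(\sigma))$. Those of $\cD_h$ have total weight $w(\sigma)N^*(t(\sigma))$ if $\sigma\in\cD_h$, and there are none otherwise. Summing over the minimal words gives
\begin{align}
w(\cD_h)=\vartheta\,w(\cS_h).\label{eq:mass}
\end{align}

Put $\varepsilon(\sigma)=z(\sigma)$ for minimal $\sigma$, and $\varepsilon(\sigma)=z(\sigma)-z(\sigma^-)$ for the other words of $\cS_h$. Then $\varepsilon\ge0$, and $z(\sigma)$ is the sum of $\varepsilon$ over the suffixes of $\sigma$ that lie in $\cS_h$. Exchanging the order of summation and using \eqref{eq:ratio},
\begin{align*}
\sum_{\sigma\in\cD_h}w(\sigma)z(\sigma)&=\sum_{\sigma\in\cD_h}\varepsilon(\sigma)w(\sigma)N^*(t(\sigma))\\
&\le\vartheta\sum_{\sigma\in\cS_h}\varepsilon(\sigma)w(\sigma)N(t(\sigma))=\vartheta\sum_{\sigma\in\cS_h}w(\sigma)z(\sigma).
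\end{align*}
Dividing by \eqref{eq:mass} proves the lemma. \hfill$\blacksquare$

\end{document}
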